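\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.25in]{geometry}
\usepackage{hyperref}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\MO}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\pr}{pr}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{step}{Step}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{nota}[thm]{Notation}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{thm}

\title[Kodaira vanishing and curves of low degree]{Kodaira vanishing and curves of low degree in positive characteristic}
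\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $L$ be an ample divisor on a smooth projective variety $X$ of dimension $n$ in characteristic $p>0$.
We show that if $-K_X$ is nef and $H^i(X,K_X+L)\neq 0$ for some $i>0$, then curves of $L$-degree at most a constant $c(n)$ sweep out a subvariety of dimension at least $i+1$, and at least $i+2$ if $p>c(n)$.
For large $p$, we obtain Kodaira vanishing in two cases:
(1) $X$ is a threefold, $K_X$ is not big, and $pL-cK_X$ is nef for an absolute constant $c$;
(2) $X$ is a fourfold of Picard number one and $-K_X$ is nef.
\end{abstract}

\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Kodaira vanishing fails in every positive characteristic \cite{Ray78}, and one would like to know which feature of a polarised variety $(X,L)$ is responsible.
For surfaces there is a good answer: a counterexample is of general type unless $p\leq 3$ \cite{Muk13}.
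Kawakami and Tanaka \cite{KT26} extended this to the first cohomology group of a threefold.
For $p>5$, they proved $H^1(X,-L)=0$ when $K_X$ is not big and $L$ is nef and big, and also when $X$ is klt, $-K_X$ is nef, and $L$ is nef with $\nu(X,L)\geq 2$.

Their proof uses the inseparable cover attached to a class in $H^1(X,-L)$, so it does not reach the other cohomology groups.
The known theorems on those groups mostly rely on a lifting \cite{DI87}, on a Frobenius splitting or a variant of it \cite{Yob19}, or on the minimal model program for threefolds \cite{Jia26}.
For a Calabi--Yau variety none of these need be available (cf.\ \cite{Tak13}).
Our main theorem applies to all cohomology groups, in all dimensions and characteristics.
It says that when $K_X$ is small compared with $L$, every failure of vanishing is caused by a large family of curves of bounded degree.

\begin{theoremA}[Theorem \ref{t main}]\label{intro main}
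For every $n$ there is an integer $c=c(n)$ with the following property.
Let $X$ be a smooth projective variety of dimension $n$ over an algebraically closed field of characteristic $p>0$.
Let $L$ be an ample divisor such that $L-cK_X$ is nef.
Let $w$ be the dimension of the union of all curves $C\subset X$ with $L\cdot C\leq c$, where $w:=0$ if there is no such curve.
Then the following hold for $i>0$.
\begin{enumerate}
\item $H^i(X,\Omega^j_X(L))=0$ for every $j$ if $i>w$.
\item $H^i(X,K_X+L)=0$ if $i\geq w$.
\item $H^i(X,K_X+L)=0$ if $i\geq w-1$ and $p>c$.
\end{enumerate}
\end{theoremA}

\begin{rem}
\begin{enumerate}
\item The assumption on $L-cK_X$ is automatic if $-K_X$ is nef.
Thus a polarised Calabi--Yau variety with only finitely many curves of degree $\leq c$ satisfies Kodaira vanishing in every characteristic.
If it has no such curve, it satisfies Bott vanishing.
\item The hypotheses are numerical. The divisor $L$ may be primitive, and $L^n$ is not bounded.
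\item Some condition on curves is needed, because Kodaira vanishing fails for certain smooth Fano varieties \cite{LR97}, \cite{Tot19}, \cite{WW26}.
The closest precedent for (1) that we know is Totaro's description of Bott vanishing on complex K3 surfaces in terms of elliptic curves of low degree \cite{Tot20}.
\end{enumerate}
\end{rem}

We use Theorem \ref{intro main} to determine how far the first theorem of \cite{KT26} extends to higher cohomology.

\begin{theoremA}[Theorem \ref{t H2}]\label{intro H2}
For every $n\geq 3$ there is an integer $c'=c'(n)$ with the following property.
Let $X$ be a smooth projective variety of dimension $n$ in characteristic $p>c'$ such that $K_X$ is not big.
Let $L$ be an ample divisor such that $pL-c'K_X$ is nef.
Then
\[
H^1(X,-L)=H^2(X,-L)=0.
\]
\end{theoremA}

\begin{rem}
\begin{enumerate}
\item The nefness assumption is optimal up to the constant: it cannot be replaced by the nefness of $(p+2)L-K_X$ (Example \ref{e Raynaud}).
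\item If $K_X$ is allowed to be big, the conclusion fails in every large characteristic, even when $2L-K_X$ is nef (Example \ref{e Kodaira}).
\item The analogous statement for $H^3(X,-L)$ is false (Example \ref{e Kodaira}).
\end{enumerate}
\end{rem}

The next application includes Calabi--Yau fourfolds of Picard number one.

\begin{theoremA}[Theorem \ref{t rank one}]\label{intro rank one}
For every $n\geq 4$ there is an integer $c''=c''(n)$ with the following property.
Let $X$ be a smooth projective variety of dimension $n$ in characteristic $p>c''$ such that $-K_X$ is nef and $\rho(X)=1$.
Then $H^j(X,-L)=0$ for every ample divisor $L$ and every $j\leq 3$.
In particular, Kodaira vanishing holds on $X$ if $n=4$.
\end{theoremA}

These results stop short of the statement one would most like to have: Kodaira vanishing for all $X$ with $-K_X$ nef, once $p$ exceeds a bound depending only on $n$.
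We do not prove it for $n\geq 4$.
By Theorem \ref{intro main}, a four-dimensional counterexample would have to contain a divisor covered by curves of bounded degree.
Also, unlike \cite{KT26}, we treat only smooth varieties and ample divisors, and our constants are very large.

\subsection{Overview of the proof of Theorem \ref{intro main}}

We first prove a version in terms of Seshadri constants, for which the bound is polynomial.

\begin{theoremA}[Theorem \ref{t Seshadri}]\label{intro Seshadri}
Set $s:=48n^2(n+1)(n+2)$.
Let $X$ be a smooth projective variety of dimension $n$ in characteristic $p>0$, and let $L$ be an ample divisor such that $L-sK_X$ is nef.
Let $W\subset X$ be a closed subset such that $\eps(L;x)\geq s$ for all $x\notin W$.
Then $H^i(X,\Omega^j_X(L))=0$ for every $j$ and every $i>\max\{\dim W,0\}$.
\end{theoremA}

The proof of Theorem \ref{intro main} has four parts.

(1) A count of weighted jets shows that all slopes of $\Omega^1_X$ on a curve $C\not\subset W$ are tiny compared with $L\cdot C$ (Proposition \ref{p slope}).

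(2) We resolve $\MO_X$ by tensor powers of $(F^e_*\MO_X)^\vee$.
This replaces $L$ by $p^eL$, at the cost of a twist by bundles built from $\Omega^1_X$ with weights of size $p^e$.
By (1), these are dominated by $p^eL$.
Nefness alone does not give vanishing for vector bundles, so we resolve once more, using the Steinberg module, to reduce to line bundles on flag bundles.
This proves Theorem \ref{intro Seshadri}.
The use of Frobenius asymptotics follows Arapura \cite{Ara04}, and the use of the Steinberg module goes back to Andersen \cite{And80} and Haboush \cite{Hab80}.

(3) A curve with small Seshadri ratio may have huge degree, but it spans a linear space of bounded dimension.
If $X$ is cut out by equations of bounded degree, it follows that a point with small Seshadri constant lies on a curve of bounded degree.
Applying this to the first multiple of $L$ for which Theorem \ref{intro Seshadri} holds with $W=\emptyset$, we bound that multiple (Proposition \ref{p good}).
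This auxiliary statement is of the kind conjectured by Murayama (see \cite{Ros26}).

(4) The conjugate spectral sequence improves the range of vanishing for $K_X+L$ by one, and by two if $p$ is large.

\subsection{Overview of the proofs of Theorems \ref{intro H2} and \ref{intro rank one}}

In the situation of Theorem \ref{intro H2}, applying Theorem \ref{intro main} to $pL$ gives
\[
H^2(X,-L)\simeq H^0(X,\Omega^1_X(-L)).
\]
We then need a vanishing theorem of Bogomolov--Sommese type (cf.\ \cite{Kaw22} for surfaces).
If the right hand side is nonzero, then $X$ is not covered by surfaces of bounded degree, since these lift.
Hence curves of bounded degree either do not cover $X$ or form a fibration.
In both cases Wronskians show that $K_X$ is big.

For Theorem \ref{intro rank one}, either $X$ has bounded degree and lifts, or a determinant of sections of a Frobenius push-forward shows that $w\leq n-2$.

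\section{Preliminaries}

\subsection{Notation}

\begin{enumerate}
\item The base field $k$ is algebraically closed of characteristic $p>0$.
Varieties, curves and surfaces are integral.
We write $F$ for the absolute Frobenius morphism.
\item $X$ always denotes a smooth projective variety of dimension $n\geq 2$. (For curves, Theorems \ref{intro main} and \ref{intro Seshadri} are immediate.)
\item A \emph{constant} is a positive number depending only on $n$. We set
\[
s:=48n^2(n+1)(n+2),\qquad D(a):=(n+2)^{\binom{n+a}{n}}.
\]
\item For an ample divisor $L$ and a smooth point $x$ of a projective variety, the \emph{Seshadri constant} is $\eps(L;x):=\inf_{C\ni x}(L\cdot C)/\mult_xC$.
If $l(m)$ is the largest integer such that $mL$ separates $l(m)$-jets at $x$, then $l(m)/m\to\eps(L;x)$ \cite[Theorem 5.1.17]{Laz04}; see \cite[Section 2]{MS14} for positive characteristic.
\item For $q=p^e$, we have $F^{e*}F^e_*\MO_X=\MO_{X\times X}/I_\Delta^{[q]}$.
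The powers of $I_\Delta$ give a filtration whose associated graded is $\Sym\Omega^1_X$ modulo the $q$-th powers of $1$-forms (cf.\ \cite{Sun08}).
We call it the \emph{canonical filtration}.
\end{enumerate}

\subsection{Varieties of bounded degree}

\begin{thm}[{\cite[Corollaire 2.8]{DI87}}]\label{t DI}
Let $Z$ be a smooth projective variety which lifts to $W_2(k)$.
Let $M$ be an ample divisor, or a nef and big divisor if $\dim Z=2$.
Then $H^j(Z,\Omega^i_Z(-M))=0$ for $i+j<\min\{\dim Z,p\}$.
\end{thm}

\begin{lem}\label{l lift}
Given $d$, there is an integer $p_0(n,d)$ with the following property.
If $p>p_0(n,d)$, then every variety $Z\subset\P^N_k$ of dimension $\leq n$ and degree $\leq d$ has a projective resolution which lifts to $W_2(k)$ and is an isomorphism over the smooth locus of $Z$.
\end{lem}

\begin{proof}
Passing to the linear span, we may assume $N<n+d$.
Only finitely many Hilbert polynomials occur \cite[Corollaire 6.11]{Kle71}.
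Hence these varieties are the geometric fibres of a flat projective family over a scheme $T$ of finite type over $\Z$.
We use Noetherian induction on $T$, which we may assume to be integral.
If $T$ lies over a single prime, we exclude that prime.
Otherwise we resolve the generic fibre, and spread the resolution out over a dense open subset $T^0\subset T$ which is smooth over $\Z$.
Every $k$-point of $T^0$ lifts to $W_2(k)$.
\end{proof}

\begin{lem}\label{l reduced}
Let $\kappa$ be a field of characteristic $p$.
An integral closed subscheme $Z\subset\P^N_\kappa$ of degree less than $p$ is geometrically reduced.
\end{lem}

\begin{proof}
The length of $Z_{\overline\kappa}$ at a generic point is a power of $p$ and is at most $\deg Z$, so it equals one.
There are no embedded points.
\end{proof}

\subsection{Osculating spaces}

\begin{nota}\label{n good}
A divisor $H$ on $X$ is \emph{good} if it is very ample, $H-K_X$ is nef, and the image of the embedding $X\subset\P^N$ given by $|H|$ is cut out by equations of degree $\leq n+2$.
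When a good divisor is fixed, degrees refer to this embedding.

For a smooth point $x$ of a variety $Y\subset\P^N$ and an integer $a\geq1$, let $\Lambda_a(x)$ be the intersection of the hyperplanes whose equations restrict to elements of $\m_{Y,x}^{a+1}$.
\end{nota}

\begin{lem}\label{l span}
\begin{enumerate}
\item If $\dim Y\leq n$, then $\dim\Lambda_a(x)<\binom{n+a}{n}$.
Moreover, $\Lambda_a(x)$ contains every subvariety $x\in Z\subset Y$ with $\dim Z>0$ and $\deg Z\leq a\mult_xZ$.
\item Let $H$ be good, let $\kappa\supset k$ be a field, and let $\Lambda\subset\P^N_\kappa$ be a linear space of dimension $\leq M$.
Then each reduced irreducible component of $X_\kappa\cap\Lambda$ has degree $\leq(n+2)^M$.
\item If $H$ is good and $\eps(H;x)<a$, then $x$ lies on a curve of degree $\leq D(a)$.
\end{enumerate}
\end{lem}

\begin{proof}
The bound in (1) is the length of $\MO_{Y,x}/\m_x^{a+1}$.
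If a hyperplane in the definition of $\Lambda_a(x)$ did not contain $Z$, it would cut out a cycle of degree $\deg Z$ with multiplicity at least $(a+1)\mult_xZ$ at $x$, which is impossible.
Part (2) is B\'ezout's inequality \cite[Example 12.3.1]{Ful98}.
In (3), by (1) and (2), $x$ lies on a positive-dimensional component of $X\cap\Lambda_a(x)$ of degree $\leq D(a)$.
We cut it down to a curve by hyperplanes through $x$.
\end{proof}

The following is a version for curves of the differentiation argument of \cite{ELN96}.

\begin{lem}\label{l propagate}
Let $H$ be good, let $C\subset X$ be a curve, and take $x\in C$.
Let $0\neq\sigma\in H^0(X,mH)$, and let $j$ be the multiplicity of $\sigma$ at a general point of $C$.
Then
\[
\mult_x\sigma\leq\bigl(m+(n+2)j\bigr)\deg C.
\]
\end{lem}

\begin{proof}
The $j$-jet of $\sigma$ is a nonzero section of $\Sym^j\Omega^1_X(mH)|_C$.
Its components are Hasse derivatives of order $j$, so they vanish at $x$ to order at least $\mult_x\sigma-j$.
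The bundle $T_X(K_X+nH)\simeq\Omega_X^{n-1}(nH)$ is a quotient of $\Omega_{\P^N}^{n-1}(n)$, hence globally generated.
Thus $\Sym^j\Omega^1_X$ is a subbundle of a direct sum of copies of $\MO_X(j(K_X+nH))$.
Taking degrees on the normalisation of $C$, we get $\mult_x\sigma-j\leq(m+(n+1)j)\deg C$.
\end{proof}

\section{Vanishing for large Seshadri constants}

\subsection{Slopes of the cotangent bundle}

\begin{prop}\label{p slope}
Let $g:T\to X$ be a morphism from a smooth projective variety.
Let $L$ be an ample divisor on $X$ with $\eps(L;x)\geq a>0$ for some $x\in g(T)$.
Then, for every saturated subsheaf $\mathcal S\subset g^*\Omega^1_X$, the divisor
\[
2g^*K_X+\frac{2(n+1)}{a}\,g^*L-c_1(\mathcal S)
\]
is pseudo-effective. The cases $\mathcal S=0$ and $\mathcal S=g^*\Omega_X^1$ are allowed.
\end{prop}

\begin{proof}
Let $T^0\subset T$ be the open subset where $\mathcal S$ is a subbundle. Its complement has codimension at least two.
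Set $\mathcal R:=g^*\Omega^1_X/\mathcal S$.
Let $\mathcal I$ be the ideal of the graph of $g$ in $T^0\times X$, and let $\mathcal J\subset\mathcal I$ be the inverse image of $\mathcal S\subset\mathcal I/\mathcal I^2$.
Set
\[
\mathcal I_l:=\sum_{2i+j\geq l}\mathcal J^i\mathcal I^j,\qquad
\mathcal Q:=\pr_{1*}\bigl(\pr_2^*\MO_X(mL)\otimes\MO/\mathcal I_{l+1}\bigr).
\]
Locally, choose generators $u,v$ of $\mathcal I$ lifting bases of $\mathcal S$ and $\mathcal R$.
Then $\mathcal J=(u)+(v)^2$, and $\mathcal Q$ is free on the monomials $u^\alpha v^\beta$ with $2|\alpha|+|\beta|\leq l$.
Filtering first by the $\mathcal I_l$ and then by the powers of $\mathcal I$, we see that $\mathcal Q$ has graded pieces
\[
\Sym^i\mathcal S\otimes\Sym^j\mathcal R\otimes g^*\MO_X(mL)\qquad(2i+j\leq l).
\]
Among these monomials, the exponent of each $u$-variable has average $\frac{l}{2(n+1)}+o(l)$, and that of each $v$-variable has average $\frac{l}{n+1}+o(l)$.
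Therefore
\[
\frac{c_1(\mathcal Q)}{\operatorname{rank}\mathcal Q}
=m\,g^*L+\frac{l}{2(n+1)}\bigl(c_1(\mathcal S)+2c_1(\mathcal R)\bigr)+o(l).
\]

Let $l=l(m)$ be the order of jets separated by $mL$ at $x$.
Then $mL$ separates $l$-jets at a general point of $g(T)$ as well.
Since $\mathcal I^{l+1}\subset\mathcal I_{l+1}$, the bundle $\mathcal Q$ is generically generated by $H^0(X,mL)$, and so $c_1(\mathcal Q)$ is effective.
Now divide by $l$, let $m\to\infty$, and use $c_1(\mathcal S)+2c_1(\mathcal R)=2g^*K_X-c_1(\mathcal S)$.
\end{proof}

\subsection{Reduction to line bundles on flag bundles}

\begin{lem}\label{l bar}
Let $N\to\MO_X$ be a surjection from a vector bundle, let $G$ be a vector bundle, and let $w\geq0$.
If $H^i(X,G\otimes N^{\otimes a})=0$ for all $i>w$ and $1\leq a\leq n$, then $H^i(X,G)=0$ for all $i>w$.
\end{lem}

\begin{proof}
Alternating sums of contractions define a complex $\cdots\to N^{\otimes2}\to N\to\MO_X\to0$.
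It is locally split exact, a homotopy being multiplication by a local section of $N$ mapping to $1$.
If $Z_a\subset N^{\otimes a}$ denotes the kernel, then for $i>w$ we get
\[
H^i(X,G)\hookrightarrow H^{i+1}(X,G\otimes Z_1)\hookrightarrow\cdots\hookrightarrow H^{i+n}(X,G\otimes Z_n)=0.\qedhere
\]
\end{proof}

\begin{nota}\label{n flag}
Let $\pi:Y\to X$ be the bundle of full flags $0=\mathcal S_0\subset\mathcal S_1\subset\cdots\subset\mathcal S_n=\pi^*\Omega^1_X$.
For $\lambda\in\Z^n$, set
\[
\mathcal L(\lambda):=\bigotimes_{a=1}^n(\mathcal S_a/\mathcal S_{a-1})^{\otimes-\lambda_a},\qquad\nabla(\lambda):=\pi_*\mathcal L(\lambda).
\]
Fix $q=p^e$.
We call $\lambda$ \emph{admissible} if $nq\geq\lambda_1\geq\cdots\geq\lambda_n\geq-nq$.
We call a vector bundle $E$ on $X$ \emph{small} if $\pi^*E$ is filtered by line bundles $\mathcal L(\mu)$ with $\mu\in[0,q]^n\cup[-q,0]^n$.
Finally, set
\[
\sigma:=(q-1)(n-1,\ldots,1,0),\qquad\sigma':=(q-1)(0,-1,\ldots,1-n).
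\]
The $\mathrm{GL}_n$-module $H^0(\sigma)$ is the Steinberg module, which is simple \cite[II.3.18, II.3.19]{Jan03}.
Its dual is therefore $H^0(\sigma')$, and so $\nabla(\sigma')\simeq\nabla(\sigma)^\vee$.
\end{nota}

\begin{lem}\label{l Steinberg}
If $E$ is small, then $E\otimes\nabla(\sigma)$ is filtered by bundles $\nabla(\lambda)$ with $\lambda$ admissible.
\end{lem}

\begin{proof}
The bundle $\pi^*E\otimes\mathcal L(\sigma)$ is filtered by line bundles $\mathcal L(\lambda)$ with $|\lambda_a|\leq nq$ and $\lambda_a-\lambda_{a+1}\geq-1$ for all $a$.
If one of these differences is $-1$, then $\mathcal L(\lambda)$ has degree $-1$ on the fibres of a $\P^1$-bundle through which $\pi$ factors, so $R\pi_*\mathcal L(\lambda)=0$.
Otherwise $\lambda$ is admissible, and $R^{>0}\pi_*\mathcal L(\lambda)=0$ by Kempf's theorem \cite[II.4.5]{Jan03}.
Now apply $\pi_*$ to the filtration.
\end{proof}

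\begin{lem}\label{l nabla}
Let $L$ be an ample divisor such that $L-sK_X$ is nef.
Let $W\subset X$ be a closed subset such that $\eps(L;x)\geq s$ for all $x\notin W$.
Set $w:=\max\{\dim W,0\}$ and $r:=2n(n+1)$.
If $q$ is sufficiently large, then
\[
H^i\bigl(X,\nabla(\lambda^1)\otimes\cdots\otimes\nabla(\lambda^r)(qL)\bigr)=0
\]
for all $i>w$ and all admissible $\lambda^1,\ldots,\lambda^r$.
\end{lem}

\begin{proof}
We may assume $w<n$. Write $E:=\nabla(\lambda^1)\otimes\cdots\otimes\nabla(\lambda^r)$.
We begin by cutting with hyperplanes, as in \cite{Kur13}.
Fix $h$ with $hL$ very ample.
Choose $X=Z_0\supset Z_1\supset\cdots\supset Z_w=:Z$, where each $Z_t$ is a general hyperplane section of $Z_{t-1}$, so that $Z\cap W$ is finite.
Consider the sequences
\[
0\to E(mL)|_{Z_{t-1}}\to E((m+h)L)|_{Z_{t-1}}\to E((m+h)L)|_{Z_t}\to0.
\]
By these and Serre vanishing, if $H^{>u}(Z_t,E(mL))=0$ for all $m\geq q$, then $H^{>u+1}(Z_{t-1},E(mL))=0$ for all $m\geq q$.
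Hence it suffices to prove that, for $q\gg0$,
\begin{equation}\label{e on Z}
H^{>0}(Z,E(mL))=0\qquad\text{for all }m\geq q.
\end{equation}

Set $\tau:=(2n+4)/s$.
Let $g:\Gamma\to Z$ be a non-constant morphism from a smooth projective curve.
Its image is not contained in $W$.
By Proposition \ref{p slope} and the nefness of $L-sK_X$, every subbundle $\mathcal S\subset g^*\Omega^1_X$ satisfies $\deg\mathcal S\leq\tau\deg g^*L$.
Taking $\mathcal S=0$ in that proposition also gives $-\deg g^*K_X\leq\tau\deg g^*L$.

Call the line bundles $\det\mathcal S_1^{-1},\ldots,\det\mathcal S_n^{-1},\det\mathcal S_n$ on $Y\times_XZ$ \emph{basic}.
Each basic bundle $B$ comes from a relatively ample line bundle on a Grassmann bundle over $Z$, which is $Z$ itself for the last two.
On that Grassmann bundle, $B+\tau L$ is nef by the preceding paragraph, and so $B+2\tau L$ is ample.
Choose $t>0$ such that $B':=t(B+2\tau L)$ is a globally generated line bundle on $Y\times_XZ$ for every basic $B$.

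Let $\rho:V\to Z$ be the $r$-fold fibre product of $Y\times_XZ$ over $Z$.
Let $B'_1,\ldots,B'_u$ be the pullbacks of the bundles $B'$ from the various factors.
For admissible $\lambda$, the bundle $\mathcal L(\lambda)$ is a product of $\lambda_1-\lambda_n+|\lambda_n|\leq3nq$ basic bundles.
Dividing the exponents by $t$ with remainder, we can write
\[
E(mL)|_Z\simeq\rho_*\bigl(\mathcal G\otimes B'^{\gamma}\bigr)(m'L),\qquad m'\geq m-6nr\tau q=m-q/2.
\]
Here $\gamma\in\Z_{\geq0}^u$, and $\mathcal G$ belongs to a finite set of line bundles independent of $q$.

Generating sections of the $B'_i$ give a closed immersion of $\Spec_V\bigoplus_\gamma B'^\gamma$ into some $V\times\mathbb A^M$.
Hence $\bigoplus_\gamma\rho_*(\mathcal G\otimes B'^\gamma)$ comes from a coherent sheaf on $Z\times\mathbb A^M$.
Serre vanishing over $\mathbb A^M$ gives $m_0$ such that $\rho_*(\mathcal G\otimes B'^\gamma)(m'L)$ has no higher cohomology for $m'\geq m_0$, for all $\gamma$ and all of the finitely many $\mathcal G$.
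Thus (\ref{e on Z}) holds for $q\geq2m_0$.
\end{proof}

\begin{thm}\label{t Seshadri}
Let $L$, $W$ and $w$ be as in Lemma \ref{l nabla}.
Then $H^i(X,\Omega^j_X(L))=0$ for every $j$ and every $i>w$.
\end{thm}

\begin{proof}
Take $q=p^e$ as in Lemma \ref{l nabla}, and set
\[
N:=(F^e_*\MO_X)^\vee\simeq F^e_*\omega_X^{1-q}.
\]
Evaluation at $1$ is a surjection $N\to\MO_X$, because $X$ is smooth.
By Lemma \ref{l bar} and the projection formula, it suffices to show that $H^{>w}(X,G_a(qL))=0$ for $1\leq a\leq n$, where
\[
G_a:=F^{e*}\Omega^j_X\otimes\omega_X^{1-q}\otimes(F^{e*}N)^{\otimes(a-1)}.
\]
This is a product of at most $n+1$ small bundles.
Indeed, $F^{e*}\Omega^j_X$ has weights in $\{0,-q\}^n$ and $\omega_X^{1-q}$ has weight $(q-1,\ldots,q-1)$.
By the canonical filtration, $F^{e*}N$ has weights in $[0,q-1]^n$.

The evaluation pairing gives a surjection
\[
M:=\bigl(\nabla(\sigma)\otimes\nabla(\sigma')\bigr)^{\otimes(n+1)}\to\MO_X.
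\]
By Lemma \ref{l bar} again, it suffices to treat $G_a\otimes M^{\otimes b}(qL)$ for $1\leq b\leq n$.
Pair each small factor of $G_a$ with its own copy of $\nabla(\sigma)$.
By Lemma \ref{l Steinberg}, $G_a\otimes M^{\otimes b}$ is filtered by tensor products of $2b(n+1)\leq r$ bundles $\nabla(\lambda)$ with $\lambda$ admissible.
Since $\nabla(0)=\MO_X$, Lemma \ref{l nabla} finishes the proof.
\end{proof}

\section{Kodaira vanishing}

\subsection{All degrees}

\begin{prop}\label{p good}
There is an integer constant $b$ such that $bA$ is good for every ample divisor $A$ on $X$ with $A-K_X$ nef.
\end{prop}

\begin{proof}
Set $\eps_0:=\min\{1,\inf_x\eps(A;x)\}>0$ and $m:=\lceil s/\eps_0\rceil$.

We first show that $H:=(n+1)m'A$ is good for every $m'\geq m$.
For $l\geq m$, the divisor $lA-sK_X$ is nef and $\eps(lA;x)\geq s$ for all $x$.
Thus $H^{>0}(X,lA)=0$ by Theorem \ref{t Seshadri}.
The ample divisor $m'A-K_X$ has Seshadri constants at least $(m-1)\eps_0>n$, so $m'A$ is base point free by \cite[Corollary 3.2]{MS14}.
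Hence $\MO_X$ is $(n+1)$-regular with respect to $m'A$.
By Mumford's lemma \cite[Theorem 1.8.5]{Laz04}, the section ring of $H$ is generated in degree one, and in particular $H$ is very ample.
For the ideal sheaf $I_X$ of $X\subset\P^N$, we have $H^1(I_X(n+1))=0$ and
\[
H^i(\P^N,I_X(n+2-i))\simeq H^{i-1}(X,(n+2-i)H)=0\qquad(i\geq2).
\]
So $I_X$ is $(n+2)$-regular, and $H$ is good.

It remains to bound $m$. Set $a:=(n+1)(s+1)$.
If $\eps_0=1$, then $m=s\leq D(a)$.
Otherwise, the good divisor $H=(n+1)mA$ satisfies $\inf_x\eps(H;x)=(n+1)m\eps_0<a$.
By Lemma \ref{l span}(3), there is a curve $C$ with $m\leq H\cdot C\leq D(a)$.
Therefore $b:=(n+1)D(a)$ works.
\end{proof}

We fix $b$ as above and set $c:=D(bs)$.

\begin{thm}\label{t main}
Let $L$ be an ample divisor such that $L-cK_X$ is nef.
Let $W$ be the union of the curves $C$ with $L\cdot C\leq c$, and set $w:=\max\{\dim W,0\}$.
Then the following hold for $i>0$.
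\begin{enumerate}
\item $H^i(X,\Omega^j_X(L))=0$ for every $j$ if $i>w$.
\item $H^i(X,K_X+L)=0$ if $i\geq w$.
\item $H^i(X,K_X+L)=0$ if $i\geq w-1$ and $p>c$.
\end{enumerate}
\end{thm}

\begin{proof}
The set $W$ is closed, since Chow varieties are proper.
As $c\geq s$, the divisors $L-sK_X$ and $L-K_X$ are nef, and $bL$ is good by Proposition \ref{p good}.
If $\eps(L;x)<s$, then $x\in W$ by Lemma \ref{l span}(3).
Hence (1) follows from Theorem \ref{t Seshadri}.

For (2) and (3), consider the complex $\mathcal K:=F_*\Omega^\bullet_X\otimes\MO_X(-L)$.
It has two spectral sequences, the first of which comes from the Cartier isomorphism:
\begin{align}
E_2^{u,v}&=H^u(X,\Omega^v_X(-L))\Longrightarrow\mathbb H^{u+v}(X,\mathcal K),\label{e conj}\\
E_1^{v,u}&=H^u(X,\Omega^v_X(-pL))\Longrightarrow\mathbb H^{u+v}(X,\mathcal K).\label{e Hodge}
\end{align}
Apply (1) to $L$ and to $pL$, and use Serre duality.
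We find that the displayed terms of both sequences vanish for $u<n-w$.

Set $j:=n-i<n$.
The differentials of (\ref{e conj}) which land in position $(j,0)$ start from positions with $u\leq j-2$.
Hence
\[
H^j(X,-L)\hookrightarrow\mathbb H^j(X,\mathcal K)\qquad\text{if }j\leq n-w+1.
\]
If $p>c$, then $pL$ has no curve of degree $\leq c$.
In this case the terms of (\ref{e Hodge}) vanish for all $u<n$, so $\mathbb H^j(X,\mathcal K)=0$. This proves (3).

For arbitrary $p$ and $j\leq n-w$, the sequence (\ref{e Hodge}) gives $\mathbb H^j(X,\mathcal K)\hookrightarrow H^j(X,-pL)$.
Repeating the argument for $pL,p^2L,\ldots$, we get $H^j(X,-L)\hookrightarrow H^j(X,-p^eL)$ for every $e$.
The latter group vanishes for $e\gg0$, which proves (2).
\end{proof}

\subsection{Degree two}

\begin{lem}\label{l H2}
Assume $n\geq3$ and $p>c$.
Let $L$ be an ample divisor such that $pL-cK_X$ is nef.
Then $H^1(X,-L)=0$ and $H^2(X,-L)\simeq H^0(X,\Omega^1_X(-L))$.
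\end{lem}

\begin{proof}
Theorem \ref{t main}(1) applies to $pL$ with $w=0$.
By (\ref{e Hodge}), we get $\mathbb H^1(X,\mathcal K)=\mathbb H^2(X,\mathcal K)=0$.
Now use the five-term exact sequence of (\ref{e conj}).
\end{proof}

\begin{prop}\label{p BS}
There is a constant $c_1$ with the following property.
If $p>c_1$ and $H^0(X,\Omega^1_X(-L))\neq0$ for some ample divisor $L$, then $K_X$ is big.
\end{prop}

\begin{proof}
Fix $0\neq\alpha\in H^0(X,\Omega^1_X(-L))$.
By Mori's cone theorem, $K_X+(n+2)L$ is ample.
Hence $H:=b(K_X+(n+2)L)$ is good.
Set $\delta:=1/(4b(n+2))$.
It suffices to prove that
\begin{equation}\label{e goal}
K_X+\delta H-\tfrac12L=(1+b\delta)K_X-\tfrac14L\quad\text{is pseudo-effective.}
\end{equation}
We define integer constants
\begin{gather*}
a_1:=(n+1)/\delta,\qquad d_1:=D(a_1),\qquad a_2:=n(d_1+1)^2/\delta,\\
a_3:=\max\Bigl\{(n+2)d_1(d_1+1),\ (n+2)^{(d_1+1)\binom{n+a_2}{n}}\Bigr\},\qquad d_3:=D(a_3),
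\end{gather*}
and take $c_1:=\max\{2d_3^2+1,\,p_0(n,d_3)\}$.

Suppose that $\eps(H;x)\geq a_1$ for some $x$.
Then (\ref{e goal}) follows from Proposition \ref{p slope}, applied to $T=X$ and the saturation of $\alpha(\MO_X(L))$.
So we may assume, by Lemma \ref{l span}(3), that every point of $X$ lies on a curve of degree $\leq d_1$.
We call such curves \emph{short}.

Let $\kappa$ be a separable closure of $k(X)$, and let $\xi\in X(\kappa)$ be the tautological point.
By Lemma \ref{l reduced}, integral subschemes of $X_\kappa$ of degree $\leq d_3$ are geometrically integral.

\setcounter{step}{0}

\begin{step}\label{s1}
Let $C\subset X_\kappa$ be a curve through $\xi$ of degree $\leq d_3$.
Then $\alpha$ restricts to a nonzero form on the smooth locus of $C$ over $\kappa$.
\end{step}

\begin{proof}[Proof of Step \ref{s1}]
The normalisation $\wt C$ has arithmetic genus at most $d_3^2<(p-1)/2$.
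By Tate's theorem, a drop in genus under extension of the base field is a multiple of $(p-1)/2$ \cite{Tat52}.
Hence $\wt C$ is smooth over $\kappa$.
A point $\wt\xi\in\wt C$ over $\xi$ has degree at most $d_3<p$, so it is $\kappa$-rational.

Let $g:\wt C\to X$ be the induced $k$-morphism.
We have an exact sequence
\[
0\to\Omega^1_{\kappa/k}\otimes_\kappa\MO_{\wt C}\to\Omega^1_{\wt C/k}\to\Omega^1_{\wt C/\kappa}\to0.
\]
If the assertion failed, then $g^*\alpha$ would lie in $\Omega^1_{\kappa/k}\otimes H^0(\wt C,-g^*L)=0$.
But its pullback by $\wt\xi$ is the generic value of $\alpha$, which is nonzero because $\kappa/k(X)$ is separable.
\end{proof}

\begin{step}\label{s2}
There is a dense open subset $U\subset X$ such that $X\cap\Lambda_{a_3}(x)$ has dimension at most one at $x$ for every $x\in U$.
\end{step}

\begin{proof}[Proof of Step \ref{s2}]
Over a dense open subset, the spaces $\Lambda_{a_3}(x)$ form a projective bundle.
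By semicontinuity of fibre dimension, it is enough to prove the assertion at $\xi$.
Suppose that it fails there.
By Lemma \ref{l span}, after cutting by hyperplanes through $\xi$, we find a surface $S\subset X_\kappa$ through $\xi$ of degree $\leq d_3$.
By Lemma \ref{l lift} and Theorem \ref{t DI}, the pullback of $\alpha$ to a resolution of $S_{\overline\kappa}$ is zero.
Thus $\alpha$ restricts to zero on the smooth locus of $S$.
Choose a hyperplane through $\xi$ containing neither $S$ nor any curve in its non-smooth locus.
A component through $\xi$ of this hyperplane section contradicts Step \ref{s1}.
\end{proof}

\begin{step}\label{s3}
After shrinking $U$, each $x\in U$ lies on a unique short curve $C_x$.
The assignment of the linear span $\langle C_x\rangle$ to $x$ is a smooth morphism $\varphi$ from $U$ to the smooth locus of a subvariety $B$ of a Grassmannian.
The fibre through $x$ coincides with $C_x$ near $x$, and in particular $\dim B=n-1$.
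\end{step}

\begin{proof}[Proof of Step \ref{s3}]
Let $C$ be a short curve through $x\in U$.
By Lemma \ref{l span}(1) and Step \ref{s2}, $C$ is an irreducible component of $X\cap\Lambda_{a_3}(x)$.
By Lemma \ref{l propagate} and the choice of $a_3$, a section of $H$ with multiplicity $>a_3$ at $x$ has multiplicity $>d_1$ at every point of $C$.
It therefore vanishes on every short curve meeting $C$.
So all these curves lie in $X\cap\Lambda_{a_3}(x)$, and a general point of $C$ lies on no other short curve.

Hence the constructible set of points lying on exactly one short curve is dense, and we may assume that it contains $U$.
The unique short curve through $\xi$ in $X_{\overline\kappa}$ is a component of $X_{\overline\kappa}\cap\Lambda_{a_3}(\xi)$, so it is defined over $\kappa$.
By uniqueness it descends to $k(X)$.
After shrinking $U$, this defines $\varphi$. Let $B$ be the closure of its image.

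The map $\varphi$ is constant on $C_x\cap U$, and its fibre through $x$ lies in $X\cap\langle C_x\rangle\subset X\cap\Lambda_{a_3}(x)$.
Thus the fibre is set-theoretically $C_x$ near $x$.
The closure of the generic fibre in $X_{k(B)}$ is a component of the intersection with a linear space of dimension $\leq d_1$.
By Lemmas \ref{l span}(2) and \ref{l reduced}, it is geometrically reduced.
Hence $\varphi$ is generically smooth, and we shrink $U$ once more.
\end{proof}

Embed $B$ by Pl\"ucker coordinates.
The map $\varphi$ is defined in codimension one, so $P:=\varphi^*\MO_B(1)$ is a divisor class on $X$.
Let $\MO_X(-K_{\mathcal F})\subset T_X$ be the saturated line bundle tangent to the fibres of $\varphi$.
Let $\mathcal N$ be the kernel of $\Omega^1_X\to\MO_X(K_{\mathcal F})$, so that $K_X=c_1(\mathcal N)+K_{\mathcal F}$.
Set $r:=\dim\langle C_x\rangle+1\leq d_1+1$.

\begin{step}\label{s4}
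The following divisors are pseudo-effective:
\[
\text{\rm(i) }K_{\mathcal F}-L,\qquad
\text{\rm(ii) }rH+\tbinom r2K_{\mathcal F}-P,\qquad
\text{\rm(iii) }c_1(\mathcal N)+\tfrac{n}{a_2}P.
\]
\end{step}

\begin{proof}[Proof of Step \ref{s4}]
(i) By Step \ref{s1}, $\alpha$ is nonzero on a general $C_x$.
So the composite $\MO_X(L)\to\Omega^1_X\to\MO_X(K_{\mathcal F})$ is nonzero.

(ii) Let $v$ be a local generator of $\MO_X(-K_{\mathcal F})$, and trivialise $H$ locally.
For $f_1,\ldots,f_r\in H^0(X,H)$, the Wronskians $\det(v^{i-1}f_j)_{1\leq i,j\leq r}$ glue to a section of $rH+\binom r2K_{\mathcal F}$.
Along $C_x$, it depends only on the restrictions of the $f_j$ to $C_x$, which lie in a space of dimension $r$.
Since $p>\deg C_x$, the Wronskian of a basis of this space is nonzero \cite[Corollary 1.8]{SV86}.
Thus these sections are proportional to the Pl\"ucker coordinates of $\varphi$, and $P$ is the mobile part of the linear system they span.

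(iii) We first show that $\eps(\MO_B(1);\varphi(x))\geq a_2$ for $x\in U$.
Otherwise, by Lemma \ref{l span}(1), there is a curve $\Gamma\subset B$ through $\varphi(x)$ whose Pl\"ucker vectors span a space of dimension at most $R:=\binom{n+a_2}{n}$.
Choose a basis consisting of such vectors.
The corresponding linear subspaces of $\P^N$ span a linear space $\Lambda$ of dimension less than $rR$, and $\Lambda$ contains every linear space parametrised by $\Gamma$.
Hence $X\cap\Lambda$ contains $\varphi^{-1}(\Gamma)$, which has dimension two at $x$.
By Lemma \ref{l span}, a component of $X\cap\Lambda$ through $x$ of dimension at least two has degree $\leq a_3$, and so lies in $\Lambda_{a_3}(x)$.
This contradicts Step \ref{s2}.

Let $l=l(m)$ be the order of jets separated by $\MO_B(m)$ at $\varphi(x)$.
Remove a closed subset of codimension at least two from $X$, so that $\varphi$ is a morphism and $\mathcal N$ is a subbundle.
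Let $\mathcal U$ be the subsheaf of the bundle of $l$-jets of $mP$ generated by $\varphi^*H^0(B,\MO_B(m))$.
Then $c_1(\mathcal U)$ is effective.
Filter $\mathcal U$ by order of vanishing.
Its $j$-th graded piece is a subsheaf of $\Sym^j\Omega^1_X(mP)$.
Since $\varphi$ is smooth at $x$, it agrees near $x$ with the subbundle $\Sym^j\mathcal N(mP)$, and so is contained in it everywhere.
Therefore $\sum_{j\leq l}c_1(\Sym^j\mathcal N(mP))$ is effective.
This class is a positive multiple of $mP+\frac ln c_1(\mathcal N)$, because $\mathcal N$ has rank $n-1$.
Letting $m\to\infty$ gives (iii).
\end{proof}

Write $\succeq$ for the order defined by pseudo-effective classes.
By Step \ref{s4} and the choice of $a_2$,
\[
K_X\succeq K_{\mathcal F}-\frac n{a_2}\Bigl(rH+\binom r2K_{\mathcal F}\Bigr)\succeq\frac12K_{\mathcal F}-\delta H\succeq\frac12L-\delta H.
\]
This is (\ref{e goal}).
\end{proof}

\begin{thm}\label{t H2}
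Assume $n\geq3$ and $p>\max\{c,c_1\}$.
Assume that $K_X$ is not big, and let $L$ be an ample divisor such that $pL-cK_X$ is nef.
Then $H^1(X,-L)=H^2(X,-L)=0$.
\end{thm}

\begin{proof}
Combine Lemma \ref{l H2} and Proposition \ref{p BS}.
\end{proof}

Theorem \ref{intro H2} follows with $c':=\max\{c,c_1\}$.

\begin{ex}\label{e Raynaud}
For odd $p$, Raynaud's surface \cite{Ray78} is a double cover $S$ of a ruled surface.
It carries a curve $E$ with $E^2>0$ and the pullback $N$ of an ample divisor on the base curve.
The divisor $A:=E+N$ is ample, $H^1(S,-A)\neq0$, and $K_S\equiv(p-3)E+(p+2)N$.
Hence $(p+2)A-K_S\equiv5E$ is nef.
Set $X:=S\times\P^1$ and $L:=A\boxtimes\MO(2)$.
Then $K_X$ is not big and $(p+2)L-K_X$ is nef, but $H^2(X,-L)\neq0$ by the K\"unneth formula.
\end{ex}

\begin{ex}\label{e Kodaira}
We use Frobenius base change of a Kodaira fibration, a device due to Szpiro \cite{Szp79}.
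Iterating Kodaira's construction over $\mathbb C$ gives a smooth family $f:\mathcal C\to S$ of curves of genus at least two, where $S$ is a smooth projective surface and the classifying map is finite.
For such a family $\omega_{\mathcal C/S}$ is ample (see \cite[Chapters 2 and 6]{HM98}).
Fix $m$ such that $mK_{\mathcal C/S}-f^*K_S$ is ample, and reduce modulo a large prime $p$.

Let $g:X\to S$ be the base change of $f$ by $F:S\to S$, and let $h:X\to\mathcal C$ be the projection.
Then $X$ is a smooth threefold and $L:=K_{X/S}=h^*K_{\mathcal C/S}$ is ample.
Since $mL-pg^*K_S$ is ample, $2L-K_X$ is nef for $p\geq m$.
The differential of $h$ kills $h^*f^*\Omega^1_S$, so it induces a splitting $\MO_X(L)\to\Omega^1_X$ of $\Omega^1_X\to\Omega^1_{X/S}$.
By Lemma \ref{l H2}, $H^2(X,-L)\neq0$ for all large $p$.

Now set $X':=X\times\P^1$ and $L':=L\boxtimes\MO(2)$.
Then $K_{X'}$ is not big, $2L'-K_{X'}$ is nef, and $H^3(X',-L')\neq0$.
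\end{ex}

\subsection{Picard number one}

\begin{thm}\label{t rank one}
There is a constant $c''$ with the following property.
Assume that $n\geq4$, $p>c''$, $-K_X$ is nef, and $\rho(X)=1$.
Then $H^j(X,-L)=0$ for every ample divisor $L$ and every $j\leq3$.
\end{thm}

\begin{proof}
Let $A$ be an ample divisor generating the group of divisors modulo numerical equivalence.
Then $H:=bA$ is good.
Every curve with $L\cdot C\leq c$ has degree at most $d:=bc$.
Set
\[
\eta:=\frac1{4(n+2)d},\qquad\gamma:=\frac{\eta^{n-1}}{4(n-1)!},
\]
and fix an integer constant $a>\max\{12nd,\,3nb/\gamma\}$.

\setcounter{step}{0}

\begin{step}\label{r1}
The assertion holds if $\eps(H;x)<a$ for every $x\in X$.
\end{step}

\begin{proof}[Proof of Step \ref{r1}]
By Lemma \ref{l span}(3), $X$ is covered by curves of degree $\leq d':=D(a)$.
We apply \cite[Theorem IV.4.16]{Kol96} to the connected $1$-cycles of degree $\leq d'$.
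It gives a dense open subset $X^0\subset X$ and a proper morphism $X^0\to Z$ whose fibres are classes for the equivalence relation generated by these cycles.
Moreover, any two points of a fibre are joined by a chain of at most $2^n$ such cycles.
If $\dim Z>0$, some nonzero effective divisor on $X$ would be disjoint from a positive-dimensional complete fibre, contrary to $\rho(X)=1$.
So any two points of $X^0$ are joined by a chain of at most $2^nd'$ curves of degree $\leq d'$.

Fix $x\in X^0$.
A nonzero section of $H$ has multiplicity zero at some point of $X^0$.
Applying Lemma \ref{l propagate} along a chain from that point to $x$, we bound its multiplicity at $x$ by an integer constant $a'$.
Thus $\Lambda_{a'}(x)=\P^N$, and $H^n\leq D(a')$ by Lemma \ref{l span}.
For $p>\max\{n,p_0(n,D(a'))\}$, we conclude by Lemma \ref{l lift} and Theorem \ref{t DI}.
\end{proof}

\begin{step}\label{r2}
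If $\eps(H;x)\geq a$ for some $x\in X$, then the union $W$ of the curves of degree $\leq d$ has dimension at most $n-2$.
\end{step}

\begin{proof}[Proof of Step \ref{r2}]
Take $q=p^e\gg0$ and set $m:=\lceil2nq/a\rceil\leq3nq/a$.
The bundle $\mathcal V:=F^e_*\MO_X(mH)$ has rank $q^n$, and its fibre at a point $y$ is $\MO_X(mH)\otimes\MO_X/\m_y^{[q]}$.
Since $mH$ separates $nq$-jets at $x$, there are $q^n$ global sections of $\mathcal V$ forming a basis at $x$.
Let $G$ be the divisor of their wedge product.
The canonical filtration gives
\[
qG\equiv c_1(F^{e*}\mathcal V)\equiv q^n\Bigl(mH+\frac{q-1}2K_X\Bigr).
\]
As $-K_X$ is nef, we get $G\equiv tA$ with $t\leq3nbq^n/a<\gamma q^n$.

Let $y$ be a smooth point of a curve $C$ of degree $\leq d$.
Choose local parameters $z,u_1,\ldots,u_{n-1}$ at $y$ with $I_C=(u_1,\ldots,u_{n-1})$, and trivialise $H$ at $y$.
Let $Q$ be the subspace of the fibre of $\mathcal V$ spanned by the monomials
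\[
z^iu^\beta\qquad(q/2\leq i<q,\ \ |\beta|<\eta q).
\]
Then $\dim Q\geq\gamma q^n$.
Suppose that $\sigma\in H^0(X,mH)$ maps into $Q$.
Then $\mult_y\sigma\geq q/2$.
Since $md\leq q/4$, Lemma \ref{l propagate} shows that $\sigma$ has multiplicity at least $\eta q$ along $C$.
Hence its image in $Q$ is zero.

Thus global sections generate a subspace of codimension at least $\gamma q^n$ in the fibre at $y$, and so $\mult_yG\geq\gamma q^n$.
By semicontinuity, this holds at every point of $W$.
If $W$ contained a prime divisor $E$, then $G-\gamma q^nE$ would be effective.
As $E$ is numerically a positive integral multiple of $A$, this contradicts $t<\gamma q^n$.
\end{proof}

In the situation of Step \ref{r2}, Theorem \ref{t main}(3) applies with $w\leq n-2$ as soon as $p>c$.
It gives $H^i(X,K_X+L)=0$ for $i\geq n-3$, and the assertion follows by Serre duality.
\end{proof}

\end{document}
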